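\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\cost}{\mathsf{cost}}

\title{A $(7/6+\eps)$-Approximation for Two-Edge-Connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent A network survives the loss of any single link exactly when it is 2-edge-connected. In the 2-Edge-Connected Spanning Subgraph problem (2-ECSS) one looks for such a network, with as few edges as possible, inside a given undirected graph. Garg, Grandoni and Jabal Ameli obtained a $\frac{118}{89}+\eps$ approximation, and a sequence of later papers lowered the factor to $\frac{59}{48}+\eps\approx1.229$.

We present a deterministic $\frac76+\eps$ approximation. The algorithm is a local search over subgraphs that are 2-edge-connected only at a small scale, with a penalty on small sets that hang from a single node. The analysis proves two inequalities for a local optimum, one by a credit argument and one by an exchange with a near-optimal solution. Their sum gives the factor $7/6$.
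\end{abstract}

\section{Introduction}

Survivable network design asks for cheap networks that keep working after a few failures. Its simplest case is the 2-edge-connected spanning subgraph problem (2-ECSS). The input is an undirected graph $G=(V,E)$ on $n$ nodes that is 2-edge-connected (2EC), that is, connected and without bridges. The goal is a smallest $S\subseteq E$ such that $(V,S)$ is 2EC. We write $\opt$ for this minimum size, so $n\le\opt\le2n$.

The problem is APX-hard \cite{CL99,F98}. The factor $3/2$ of Khuller and Vishkin \cite{KV94} was improved to $17/12$ in \cite{CSS01} and to $4/3$ in \cite{HVV19,SV14}. Garg, Grandoni and Jabal Ameli \cite{GGJ23} reached $\frac{118}{89}+\eps$. Their framework then gave $1.3+\eps$ \cite{KN23}, $5/4$ \cite{BGG25}, $5/4-\eta$ with $\eta\ge10^{-6}$ \cite{HLL26}, and $\frac{1040}{833}+\eps$ \cite{J26}. The best factor in the literature is $\frac{59}{48}+\eps$. It combines the work of Jabal Ameli \cite{J26} with the approximation scheme of Noguchi and Terao \cite{NT26} for 2-matchings without triangles and 4-cycles.

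The algorithms in this framework start from a 2-edge-cover and pay about one extra edge for each of its short cycles. Excluding all cycles of length at most five is NP-hard \cite{CP80}, so $6/5$ is a natural limit for them. We go below this limit with a different method.

\begin{theorem}\label{thm:main}
For every constant $\eps>0$, 2-ECSS admits a deterministic polynomial-time $(\frac76+\eps)$-approximation algorithm.
\end{theorem}

Section~\ref{sec:overview} describes the algorithm and derives the theorem from a few lemmas. The omitted proofs are in the appendix.

\subsection{Related Work}

For the 2-vertex-connected (2VC) version of the problem, a $\frac97+\eps$ approximation follows from \cite{J26,NT26}. For Matching Augmentation, where the edges of a given matching are free, Alimi and M\"omke \cite{AM26} give a $3/2$ approximation.

2-ECSS is essentially at least as hard to approximate as $(1,2)$-TSP. Indeed, join a new node by two parallel edges to every node of the graph of unit distances. A cover of the old nodes by $p$ disjoint paths gives a solution with $n+p$ edges, and an ear decomposition gives the converse. The best published factor for $(1,2)$-TSP that we know of is $8/7$, obtained by Berman and Karpinski \cite{BK06} with local search. We do not reach $8/7$ for 2-ECSS, and leave this as an open problem.

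\section{Overview of our Approach}\label{sec:overview}

We assume that $1/\eps\ge10$ is an integer and prove the factor $\frac76+O(\eps)$. The notation $O(\cdot)$ hides only absolute constants. We fix
\[
k=\frac1\eps+1,\qquad q=\frac{4k}\eps,\qquad M=\frac q\eps,\qquad D=4M(M+2),\qquad K=\frac{DM}{\eps^2}.
\]
For an edge set $S$ and a node set $Z$, let $d_S(Z)$ be the number of edges of $S$ with exactly one endpoint in $Z$.

\subsection{A Reduction to Structured Graphs}

A small vertex cut with two large sides can be contracted at little cost. This was done for cuts of size two in \cite{GGJ23} and of size up to four in \cite{HLL26}. We do it for size up to $k$.

\begin{definition}[structured graph]
A \emph{small separation} of $G$ is a partition $(A,U,B)$ of $V$ such that $|U|\le k$, $|A|,|B|\ge q$, no edge joins $A$ to $B$, and both $G[A\cup U]$ and $G[B\cup U]$ are connected. A graph is \emph{structured} if it is simple and 2EC, has at least $2M$ nodes, and has no small separation.
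\end{definition}

\begin{lemma}\label{lem:reduction}
A deterministic polynomial-time $\alpha$-approximation for structured graphs yields a deterministic polynomial-time $(\alpha+\eps)$-approximation for all graphs.
\end{lemma}

From now on $G$ is structured. We use a theorem of Nagamochi and Ibaraki \cite{NI92}: for every $h$, one can compute a spanning subgraph of a simple graph with at most $hn$ edges in which any two nodes are joined by $\min\{h,\kappa\}$ internally disjoint paths, where $\kappa$ is the maximum number of such paths in the whole graph. Let $E_0$ be this subgraph for $h=M+2$, and call its edges \emph{reserve} edges. An omitted edge is itself one more path between its endpoints. Hence the endpoints of every edge of $E\setminus E_0$ are joined by $M+2$ internally disjoint reserve paths. In particular $E_0$ is 2EC.

In a structured graph, a subgraph with few disjoint violated cuts is cheap to repair.

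\begin{lemma}[Completion]\label{lem:completion}
Let $S\subseteq E$. Suppose that every family of disjoint sets $\emptyset\ne Z\subsetneq V$ with $d_S(Z)\le1$ has at most $p$ members. Then in polynomial time one can make $S$ a 2EC spanning subgraph by adding $O(pq+\eps n)$ reserve edges.
\end{lemma}

Both lemmas are proved in Section~\ref{sec:reduction}.

\subsection{A Local Search over Relaxed Solutions}

Let $R_0$ consist of one arbitrary node and of all nodes with more than $D$ reserve edges. Then $|R_0|\le n/M$.

\begin{definition}[relaxed solution]
Let $H\subseteq E$ and $R_0\subseteq R\subseteq V$, and let $w$ give a positive integer weight to each node outside $R$. The nodes of $R$ are \emph{ground} nodes and have infinite weight. A node set is \emph{small} if its weight is at most $K$. The triple $(H,R,w)$ is a \emph{relaxed solution} if:
\begin{enumerate}\itemsep0pt
\item[(i)] $d_H(Z)\ge2$ for every small $Z\ne\emptyset$;
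\item[(ii)] $d_H(Z)\ge1$ for every $Z\ne\emptyset$ with $w(Z)\le4K$;
\item[(iii)] every node is incident to at most $D$ edges of $H\setminus E_0$.
\end{enumerate}
A \emph{pendant set} with \emph{root} $u\notin R$ is a small connected component of $H-u$. If there are $\lambda$ pendant sets, we define
\[
\cost(H,R,w)=|H|+(1-\eps)\lambda+M|R|+\eps\,w(V\setminus R).
\]
\end{definition}

A \emph{move} turns a relaxed solution into another one. Its \emph{size} is the number of edges added or deleted, plus the number of nodes whose weight changes. It is \emph{improving} if it decreases the cost.

The algorithm starts from a minimal 2EC spanning subgraph of $E_0$, with $R=R_0$ and unit weights. It applies improving moves of size at most $C$, for a constant $C=C(\eps)$, until there is none. Then it applies Lemma~\ref{lem:completion} to $H$.

The initial cost is at most $5n$. Thus every relaxed solution that we will consider satisfies
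\begin{equation}\label{eq:bounds}
|H|,\lambda=O(n),\qquad |R|\le\frac{5n}M,\qquad \frac{w(V\setminus R)}K\le p_0:=\frac{5\eps n}{DM}.
\end{equation}

\begin{lemma}\label{lem:local}
For a large enough constant $C$, the local search ends with a relaxed solution $(H_0,R,w)$ such that $|H_0|\le\frac76\opt+O(\eps n)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Costs are multiples of $\eps$, so there are $O(n/\eps)$ iterations. Each one examines polynomially many moves. By (i) and \eqref{eq:bounds}, Lemma~\ref{lem:completion} applies to $H_0$ with $p=|R|+p_0=O(n/M)$, and it adds $O(\eps n)$ edges. The claim follows from Lemmas~\ref{lem:local} and~\ref{lem:reduction} by rescaling $\eps$.
\end{proof}

\subsection{Moving Towards a Guide}\label{sec:towards}

The rest of this section concerns only the analysis. Fix the local optimum $(H_0,R,w)$. We compare it with a near-optimal solution $F$, the \emph{guide}, whose edges can be added without violating (iii).

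\begin{lemma}\label{lem:guide}
There is a 2EC spanning subgraph $F$ with $|F|\le\opt+O(\eps n)$ such that $H_0\cup F$ satisfies (iii).
\end{lemma}

Fix a spanning forest of $F$ whose set of roots is $R$. Every node outside $R$ then has a \emph{parent edge} and a depth. Let $W=1/\eps$. Choose $i$ such that at most $\eps n$ nodes have depth congruent to $i$ modulo $W$, and call these nodes \emph{exceptional}. The parent edge of a node of depth $d$ gets the \emph{reward} $\omega=2W-((d-i-1)\bmod W)$. The other edges of $F$ get reward $2W$, and edges outside $F$ get reward $0$. We need two properties:
\begin{itemize}\itemsep0pt
\item any two edges of $F$ together have a larger reward than any single edge;
\item if $v$ is the parent of $v'$ and $v\notin R$ is not exceptional, then the parent edge of $v$ has a larger reward than that of $v'$.
\end{itemize}

A move is \emph{elementary} if it has size at most $3DK$ and uses only edges of $H_0\cup F$. Its \emph{support} is the set of nodes outside $R_0$ at which an edge or a weight changes. A \emph{progress move} is an elementary move that preserves $|H|$, $R$ and $w$, does not increase the cost, and increases $\omega(H)$.

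The algorithm cannot recognize progress moves. Still, we may assume that almost none is available. The proof adapts the argument that Noguchi and Terao \cite{NT26} devised for 2-matchings.

\begin{lemma}\label{lem:quiet}
For a large enough constant $C$, there is a relaxed solution $(H,R,w)$ with $H\subseteq H_0\cup F$, $|H|=|H_0|$ and cost at most $5n$, such that:
\begin{enumerate}\itemsep0pt
\item[(a)] it has no improving elementary move;
\item[(b)] some set of at most $\eps n/(DK)$ nodes meets the support of each of its progress moves.
\end{enumerate}
\end{lemma}

Lemmas~\ref{lem:guide} and~\ref{lem:quiet} are proved in Section~\ref{sec:guide}. From now on $H$ is as in Lemma~\ref{lem:quiet}. We call an edge \emph{common} if it is in $H\cap F$, \emph{wrong} if it is in $H\setminus F$, and \emph{missing} if it is in $F\setminus H$.

\subsection{A Decomposition into Chains}

To describe $H$, we split every ground node into one ground copy per incident edge of $G$. We use three kinds of subgraphs of $H$, called \emph{pieces}. A piece has one or two \emph{terminals}, and its other nodes form its \emph{interior}. It contains all edges of $H$ at its interior nodes and all pendant sets rooted at them. Apart from these pendant sets, the pieces have the following form.
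\begin{itemize}\itemsep0pt
\item A \emph{chain} with terminals $s,t$ is a sequence of \emph{links} in series. Each link is an edge or a knot, and a chain is never a single knot. The node shared by two consecutive links is a \emph{joint}.
\item A \emph{knot} with terminals $x\ne y$ is a 2VC union of at least two chains, its \emph{members}, which meet only in their terminals. The terminals of members, other than $x$ and $y$, are its \emph{branch nodes}.
\item A pendant set together with its root $u$ is a piece with the single terminal $u$. Either it is a union of members with at least one branch node, or it is a \emph{loop}, that is, a chain with $s=t=u$ whose first and last links are edges.
\end{itemize}
For a chain $Y$, the graph $H-Y$ is obtained by deleting the edges and the interior of $Y$.

\begin{definition}[regular chain]
Every loop is \emph{regular}. A chain $Y$ with interior $X$ and terminals $s\ne t$ is \emph{regular} if the following hold for both orderings $(p,p')$ of $s,t$.
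\begin{enumerate}\itemsep0pt
\item[(R1)] In $H-Y$, the node $p$ is connected to $p'$ or to a ground node.
\item[(R2)] No small connected set of $H-Y$ that contains $p$ but not $p'$ is cut off from the rest of $H-Y$ by one edge, or by one node other than $p'$.
\item[(R3)] If $Z$ is the component of $H-p'$ containing $p$ and $Z\setminus X$ is small, then $Z$ is small.
\end{enumerate}
\end{definition}

\begin{lemma}[Decomposition]\label{lem:decomposition}
The edges of $H$ can be partitioned into \emph{top} chains that have small interiors and meet only in their terminals. Among the top chains and all chains nested in them, only $O(\eps n/M)$ are not regular.
\end{lemma}

A regular chain can be taken out and put back in a different way without harming the rest of $H$.

\begin{lemma}[Exchange]\label{lem:exchange}
Let $Y$ be a regular chain with interior $X$, and let $t$ be a terminal of $Y$. Obtain $H'$ by replacing the edges of $Y$ with edges of $H_0\cup F$ incident to $X$, so that $d_{H'}(Z)\ge2$ for all $\emptyset\ne Z\subseteq X$. Assume one of the following:
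\begin{enumerate}\itemsep0pt
\item[(a)] $H'[X\cup\{t\}]$ is connected, and $w'=w$;
\item[(b)] $w'$ arises from $w$ by adding $w(X)$ to $w(t)$ and resetting the weights in $X$ to $1$.
\end{enumerate}
Then $(H',R,w')$ is a relaxed solution, and the number of pendant sets not contained in $X$ does not increase.
\end{lemma}

Both lemmas are proved in Section~\ref{sec:chains}.

\subsection{Two Inequalities}

Let $\chi$ be the number of edges of $F$ that join the interiors of two different top chains. Let $\Lambda$ be the number of pendant sets contained in the interior of a top chain, and let $n'=|V\setminus R|$.

The first inequality says that $\chi$ must be large if $H$ is much larger than $F$.

\begin{lemma}[Rewiring]\label{lem:rewiring}
$|H|-|F|\le\chi-\Lambda+(|F|-n')+O(\eps n)$.
\end{lemma}
\begin{proof}
Let $Y$ be a top chain with interior $X$. Replace its $|Y|$ edges by the set $F_Y$ of all edges of $F$ incident to $X$. If $Y$ is regular, change the weights as in Lemma~\ref{lem:exchange}(b), at a cost of at most $\eps|X|$.

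If $Y$ is not regular, add its terminals to $R$, at a cost of at most $2M$. The conclusion of Lemma~\ref{lem:exchange} holds here too. Indeed, every component of $H-Y$ is now grounded or is a component of $H$, which gives (ii). Let $Z\not\subseteq X$ be a small connected set with a single neighbor $u$ in the new solution. A component of $H[Z\setminus X]$ contains no terminal. So it keeps the at least two edges leaving it in $H$, all of which go to $u$. Unless $u$ is ground, this component was a pendant set with root $u$, and it determines $Z$.

Let $\Lambda_Y$ and $\xi_Y$ be the numbers of pendant sets contained in $X$ before and after the move. The move is elementary, hence not improving, so
\[
|Y|+(1-\eps)\Lambda_Y\le|F_Y|+\xi_Y+\eps|X|+2M\cdot[Y\text{ is not regular}].
\]
A set counted by $\xi_Y$ is a component of $F-u$ that avoids $R$, for some $u\notin R$. Distinct such sets correspond to distinct blocks of the 2EC graph obtained from $F$ by contracting $R$. Each block contains a cycle, so $\sum_Y\xi_Y\le|F|-n'$. Also $\sum_Y|F_Y|\le|F|+\chi$. Summing over $Y$ gives the claim.
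\end{proof}

The second inequality uses the scarcity of progress moves. Suppose that a chain begins with a wrong edge. Then its first joint has no missing edge to the outside, since that edge could replace the wrong one. Rotations in the style of P\'osa \cite{P76} show the same for further nodes. In this way a chain with two wrong ends typically traps five edges of $F$, none of which is counted by $\chi$. Section~\ref{sec:credits} turns this into a credit scheme that works through all levels of the decomposition.

\begin{lemma}[Credits]\label{lem:credits}
$5(|H|-|F|)\le n'-\chi+\Lambda+O(\eps n)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
The sum of Lemmas~\ref{lem:rewiring} and~\ref{lem:credits} is $6(|H|-|F|)\le|F|+O(\eps n)$. Now use $|H|=|H_0|$ and Lemma~\ref{lem:guide}.
\end{proof}

\begin{thebibliography}{99}\itemsep0pt
\bibitem{AM26} M.~Alimi and T.~M\"omke. A 3/2-approximation for matching augmentation relative to the cut LP. arXiv:2612.37593.
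\bibitem{BK06} P.~Berman and M.~Karpinski. 8/7-approximation algorithm for (1,2)-TSP. In \emph{SODA}, 2006.
\bibitem{BGG25} M.~Bosch-Calvo, M.~Garg, F.~Grandoni, F.~Hommelsheim, A.~Jabal Ameli, and A.~Lindermayr. A 5/4-approximation for two-edge connectivity. In \emph{STOC}, 2025.
\bibitem{CSS01} J.~Cheriyan, A.~Seb\H{o}, and Z.~Szigeti. Improving on the 1.5-approximation of a smallest 2-edge connected spanning subgraph. \emph{SIAM J. Discrete Math.}, 14, 2001.
\bibitem{CP80} G.~Cornu\'ejols and W.~Pulleyblank. A matching problem with side conditions. \emph{Discrete Math.}, 29, 1980.
\bibitem{CL99} A.~Czumaj and A.~Lingas. On approximability of the minimum-cost $k$-connected spanning subgraph problem. In \emph{SODA}, 1999.
\bibitem{F98} C.~G. Fernandes. A better approximation ratio for the minimum size $k$-edge-connected spanning subgraph problem. \emph{J. Algorithms}, 28, 1998.
\bibitem{GGJ23} M.~Garg, F.~Grandoni, and A.~Jabal Ameli. Improved approximation for two-edge-connectivity. In \emph{SODA}, 2023. arXiv:2209.10265.
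\bibitem{HLL26} F.~Hommelsheim, A.~Lindermayr, and Z.~Liu. A better-than-5/4-approximation for two-edge connectivity. In \emph{SODA}, 2026.
\bibitem{HVV19} C.~Hunkenschr\"oder, S.~Vempala, and A.~Vetta. A 4/3-approximation algorithm for the minimum 2-edge connected subgraph problem. \emph{ACM Trans. Algorithms}, 15, 2019.
\bibitem{J26} A.~Jabal Ameli. Improved approximations for two-edge-connected and two-vertex-connected spanning subgraphs. arXiv:2612.46466.
\bibitem{KV94} S.~Khuller and U.~Vishkin. Biconnectivity approximations and graph carvings. \emph{J. ACM}, 41, 1994.
\bibitem{KN23} Y.~Kobayashi and T.~Noguchi. An approximation algorithm for two-edge-connected subgraph problem via triangle-free two-edge-cover. In \emph{ISAAC}, 2023.
\bibitem{NI92} H.~Nagamochi and T.~Ibaraki. A linear-time algorithm for finding a sparse $k$-connected spanning subgraph of a $k$-connected graph. \emph{Algorithmica}, 7, 1992.
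\bibitem{NT26} T.~Noguchi and T.~Terao. A simple PTAS for square-free 2-matching. arXiv:2612.02081.
\bibitem{P76} L.~P\'osa. Hamiltonian circuits in random graphs. \emph{Discrete Math.}, 14, 1976.
\bibitem{SV14} A.~Seb\H{o} and J.~Vygen. Shorter tours by nicer ears. \emph{Combinatorica}, 34, 2014.
\bibitem{T66} W.~T. Tutte. \emph{Connectivity in Graphs}. University of Toronto Press, 1966.
\end{thebibliography}

\appendix

\section{Reduction to Structured Graphs}\label{sec:reduction}

\begin{proof}[Proof of Lemma~\ref{lem:reduction}]
We proceed recursively. Graphs with fewer than $2M$ nodes are solved exactly. An instance splits without loss at a cut node, and self-loops and parallel edges can be dropped without loss from a 2VC graph with at least three nodes (see \cite{GGJ23}).

A small separation $(A,U,B)$ can be found in polynomial time if there is one. Guess $U$. For each side, guess at most $k+q$ components of $G-U$ that make it large enough and connect $U$. Assign the other components arbitrarily.

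Given a small separation, contract $U$ in $G[A\cup U]$ and in $G[B\cup U]$. Both graphs are 2EC, and their optima sum to at most $\opt$. Let $S_A$ and $S_B$ be recursive solutions for them. Add at most $k$ edges of $G[A\cup U]$ to $S_A$ so as to connect $A\cup U$, and do the same for $S_B$. No edge of $S_A$ is a bridge of the union: after its deletion every node of $A$ still reaches $U$, and $B\cup U$ is connected. The same holds for $S_B$. Each remaining bridge is one of the added edges, and we cover it with one more edge. In total we add at most $4k$ edges.

Call $|V|-1$ the measure of an instance. In every split, the measures of the two subinstances sum to at most that of the instance. For a small separation both measures are at least $q$. So at most $n/q$ small separations are used, and they cost at most $4kn/q=\eps n$ edges.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:completion}]
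Let $(V_1,V_2)$ partition $V$ into two connected sets of at least $2q$ nodes each. We claim that $E_0$ contains a matching of size $k$ between them. Otherwise, by K\"onig's theorem, a minimum vertex cover $U$ of the reserve edges between them has fewer than $k$ nodes. It also covers every other edge between them, because the endpoints of such an edge are joined by more than $k$ internally disjoint reserve paths. By minimality, each node of $U$ has a neighbor on the other side. So $(V_1\setminus U,U,V_2\setminus U)$ is a small separation, a contradiction.

Make $S$ connected with at most $p$ reserve edges, and consider the tree of its 2EC components. It has at most $p$ leaves. We work in phases, each of which decreases the number of leaves.

In a phase we pick a leaf $Z$ and repeatedly add a new reserve edge leaving it. If the tree path covered by this edge contains a node of degree at least three or a second leaf, the phase ends. Otherwise $Z$ absorbs this path and remains a leaf. In each phase there are $O(q)$ steps with $|Z|<2q$ or $|V\setminus Z|<2q$.

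In any other step, the claim gives $k-1$ new edges leaving $Z$ with distinct outer endpoints. If none of them ends the phase, all these endpoints lie on one tree path starting at $Z$. We take the edge that reaches farthest, so $Z$ absorbs at least $k-1$ nodes. The sum of $\min\{|Z'|,k\}$ over all 2EC components $Z'$ then drops by at least $k-1$. This sum is at most $n$ and never increases. Hence there are at most $\eps n$ such steps overall.
\end{proof}

\section{The Guide and Progress Moves}\label{sec:guide}

\begin{proof}[Proof of Lemma~\ref{lem:guide}]
Start with an optimal solution $F$. Let $T$ be the set of nodes of degree more than $D/2$ in $H_0$ or in $F$, so $|T|=O(n/D)$. We remove all non-reserve edges at $T$ from $F$, while maintaining $d_F(Z)\ge2$ for every $Z\subseteq V\setminus T$ with $1\le|Z|\le M$.

Delete one such edge $yu$, with $u\in T$. Every set that now violates the invariant contains $y$ and has one leaving edge. Any two such sets $Z,Z'$ are nested, since otherwise
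\[
4\le d_F(Z\setminus Z')+d_F(Z'\setminus Z)\le d_F(Z)+d_F(Z')=2 .
\]
The node $y$ has at least $M+2$ reserve edges. So if there are violated sets, some reserve edge at $y$ is not in $F$ and leaves the largest of them. We add this edge, which restores the invariant.

At the end $|F|\le\opt$. Apply Lemma~\ref{lem:completion} with $p=|T|+n/M$. In $H_0\cup F$, a node of $T$ has only the non-reserve edges of $H_0$, and any other node has at most $D/2+D/2$ non-reserve edges.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:quiet}]
The graph $\Gamma=(V,H_0\cup F)-R_0$ has maximum degree at most $2D$. For subsets of $H_0\cup F$, condition (iii) is automatic. Conditions (i) and (ii) need to be checked only on connected sets of $\Gamma$ with at most $4K$ nodes. Whether such a set violates them, or is pendant, depends only on its incident edges and on the weights of its nodes and neighbors.

Call two moves \emph{far} if their supports have distance more than $4K+1$ in $\Gamma$, and \emph{near} otherwise. Performing a move affects neither the validity nor the change in cost of a move far from it.

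Starting from $H_0$, run $T$ rounds, where $T$ is a constant fixed below. In each round, perform a maximal family of pairwise far progress moves of the current solution.

Suppose that after some number of rounds there is an improving elementary move. Keep this move and go backwards through the rounds. In each round, keep the moves that are near a kept move of a later round. The moves of one round have disjoint supports and $\Gamma$ has bounded degree. So each round multiplies the number of kept moves by at most a constant depending on $\eps$. A discarded move is far from all kept moves of its own and later rounds. Hence the kept moves can be performed on $H_0$ in their original order, with the same changes in cost. Together they form an improving move whose size is bounded in terms of $\eps$ and $T$. For large $C$ this contradicts local optimality. So (a) holds at the start of every round.

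The reward is an integer between $0$ and $2W|F|$. Thus some round performs at most $2W|F|/T$ moves. Let $H$ be the solution at the start of that round. By maximality, every progress move of $H$ is near one of these moves. This gives (b) if $T$ is large enough in terms of $\eps$.
\end{proof}

\section{Chains}\label{sec:chains}

We first note a consequence of (ii). Let $Z$ and $Z'$ be components of $H-u$ and $H-u'$, each of weight at most $2K$. We cannot have both $u'\in Z$ and $u\in Z'$, since then $d_H(Z\cup Z')=0$. It follows that $Z$ and $Z'$ are nested or disjoint. If they are disjoint, then $u'\notin Z$ and $u\notin Z'$. In particular, the pendant sets form a laminar family.

\begin{proof}[Proof of Lemma~\ref{lem:decomposition}]
The construction is a local version of the decomposition of a graph along its 2-vertex-cuts \cite{T66}.

\paragraph{Layers.}
The \emph{core} is $H$ minus all pendant sets. The \emph{layer} of a pendant set $Z$ with root $u$ is $H[Z\cup\{u\}]$ minus the pendant sets strictly inside $Z$. The core counts as a layer too. The \emph{anchors} of the core are its ground nodes, and the only anchor of the layer of $Z$ is $u$. Every other node of a layer \emph{carries} the pendant sets rooted at it, and we include them when we measure weights. By (i) and the definition of pendant sets:
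\begin{quote}
$(*)$ A nonempty small set of non-anchor nodes of a layer has at least two neighbors in the layer, unless it is the whole layer of a pendant set minus its root.
\end{quote}

\paragraph{Merging.}
In each layer we maintain a partition of the edges into \emph{parts}. Each part is a sequence of links, and we view it as an edge between its terminals. Initially every edge is a part. If some non-anchor node is incident to exactly two parts, once each, we concatenate them.

When this is not possible, we look for a \emph{candidate}. This is a connected set of at least two parts with exactly two boundary nodes, whose other nodes form a small set. Here a boundary node is an anchor or a node incident to a part outside the set. If a candidate exists, we take a minimal one $J$, with boundary nodes $x,y$. We replace it by a new part whose only link is the knot $J$. We stop when neither step applies.

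We check that $J$ is 2VC. By $(*)$ it has no part with equal terminals, and every component of $J-z$ contains $x$ or $y$, for each node $z$ at which parts meet. So if such a $z$ is a cut node, it differs from $x,y$ and separates them. It is incident to at least three parts, so one of its two sides is a smaller candidate, a contradiction. Finally, replacing parts by their links preserves 2-vertex-connectivity.

\paragraph{Conditions (R1) and (R2).}
Let $Y$ be a part with distinct terminals $p,p'$. Assume that $Y$ belongs to a minimal candidate $J$, or that $Y$ is a final part that is not a bridge of its layer when all ground nodes are identified. Then (R1) holds within the layer.

Suppose that a set $Z\ni p$, cut off by a node or an edge $u$, violates (R2). The path given by (R1) passes through $u$. If $u$ is a terminal of some part, let $z=u$. Otherwise $u$ lies in a part $Y'$ that has exactly one terminal $z$ in $Z$. Consider the parts other than $Y$ and $Y'$ that have a terminal in $Z$. Their only boundary nodes are $p$ and $z$, and their other nodes lie in $Z$. Since no concatenation applies at $p$, property $(*)$ gives $z\ne p$ and shows that there are at least two such parts. So they form a candidate.

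If $Y$ is final, this is a contradiction. If $Y$ belongs to $J$, minimality shows that every violating set contains $x$ or $y$. Say $x\in Z$. The component of $p'$ in $J-Y-u$ must then contain $y$, since otherwise it is a violating set that avoids $x$ and $y$. As $J-Y$ is connected, $u$ is an edge or an interior node of $J$. The node $x$ lies in a small set cut off by $u$, so it is not an anchor and has a part outside $J$. Hence $Z$ contains nodes of the layer outside $J$, and their only neighbor is $x$. This contradicts $(*)$.

\paragraph{The pieces.}
The layer of a pendant set is 2EC by (i). If a non-anchor node survives in it, the final parts are the members of the pendant piece. Otherwise there is one final part, with both ends at the root. If its end links are edges, it is a loop. If an end link is a knot, we split the part at the other terminal of that knot, which becomes a branch node. The rest of the part satisfies (R1) and (R2), because the knot joins its terminals by two internally disjoint paths.

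In the core, we cut each final part whose interior is not small at joints, greedily, into parts with small interiors. By \eqref{eq:bounds} this creates $O(p_0)$ parts.

The core also has only $O(p_0)$ final parts that are bridges. To see this, identify the ground nodes and consider the forest of 2EC components formed by the final parts. An ungrounded component of degree at most two is not small, as otherwise (i) or $(*)$ would fail or a merging step would apply. So there are at most $p_0+1$ components of degree at most two, and the bound follows.

Last, whenever a final part or a member is a single knot, we replace it by the members of that knot. The top chains are the parts of the core together with, recursively, the loops and members of the pendant sets rooted at terminals of top chains. All but $O(p_0)$ of the chains that are not loops satisfy (R1) and (R2).

\paragraph{Condition (R3).}
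Let $Y$ satisfy (R1) and violate (R3) with the component $Z$ of $H-p'$. Then $K<w(Z)\le2K$. Suppose that another such set $Z'$, a component of $H-u$, is strictly contained in $Z$. Then $u\in Z$. As $Z'$ is not small, it meets both $X$ and $Z\setminus X$, so it contains $p$. But $p$ has two internally disjoint paths to $p'$, one in $Y$ and one in $H-Y$, and they cannot both contain $u$.

So these sets are disjoint, and there are at most $p_0$ of them. Each determines its node $p'$, which is not ground and has degree at most $2D$. The chains with terminal $p'$ induce distinct sets of edges at $p'$, which form a laminar family. So there are at most $4D$ such chains. In total $O(Dp_0)=O(\eps n/M)$ chains are not regular.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:exchange}]
Condition (iii) holds by Lemma~\ref{lem:guide}. By (R1), every component of $H-Y$ is grounded, or is a component of $H$, or contains all terminals of $Y$. In the last case its weight exceeds $3K$, and in $(H',w')$ it gets back either $X$ or the weight of $X$. No component of $H'$ lies inside $X$. This proves (ii).

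Let $Z\not\subseteq X$ be connected in $H'$ and small for $w'$, with a single neighbor $u$. Then $u\notin X$, since otherwise $Z\setminus X$ is a union of components of $H-Y$. Let $Z_1$ be a component of $(H-Y)[Z\setminus X]$. Its only neighbor in $H-Y$ is $u$. Put $Z^*=Z_1$ if $Z_1$ contains no terminal, and $Z^*=Z_1\cup X$ otherwise.

If $Z_1$ contains exactly one of two distinct terminals, then by (R2) the node $u$ is the other terminal, and $H-Y$ has two edges between $Z_1$ and $u$. So $Z^*$ is a component of $H-u$ in every case.

The set $Z^*$ is small for $w$. This is clear if $Z_1$ contains no terminal. It follows from (a) or (b) if $t\in Z_1$, and from (R3) in the remaining case. If $Z_1$ contains no terminal or all of them, then (i) applied to $Z^*$ again gives two edges of $H-Y$ between $Z_1$ and $u$.

Hence $d_{H'}(Z)\ge2$, which proves (i). Moreover $Z^*$ is a pendant set of $H$ not contained in $X$, and it determines $u$ and $Z$.
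\end{proof}

\section{A Credit Assignment Scheme}\label{sec:credits}

In this section we prove Lemma~\ref{lem:credits}. Call a chain \emph{bad} if it is not regular, or has an exceptional joint, or admits a progress move that changes only edges incident to its interior. A node is a joint of at most one chain and is interior to at most $K$ chains. By Lemmas~\ref{lem:quiet} and~\ref{lem:decomposition}, there are $O(\eps n)$ bad chains.

The \emph{credit} $\varphi(P)$ of a piece $P$ with interior $X$ is the sum of the following terms:
\begin{itemize}\itemsep0pt
\item $1$ for each node of $X$, and $1$ for each pendant set rooted in $X$;
\item $-5$ for each wrong edge of $P$;
\item for each missing edge incident to $X$: $5$ if both its endpoints are in $P$, and $2$ otherwise;
\item $8$ for each bad chain in $P$, including $P$ itself.
\end{itemize}
An edge of $F$ at a terminal $s$ \emph{enters} $P$ if it belongs to $P$ or ends in $X$. Let $a_s(P)=1$ if the parent edge of $s$ enters $P$, and $a_s(P)=0$ otherwise.

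A \emph{wire} is a chain with two links, both common edges, such that one of them is the parent edge of the joint and no other edge enters the chain. If a wire with terminals $s,t$ has $a_s=1$, then $s$ is a descendant of $t$, and so $a_t=0$.

\begin{lemma}\label{lem:invariant}
Every piece $P$ has $\varphi(P)\ge0$, and $\varphi(P)\ge1$ if some edge enters it. Moreover:
\begin{enumerate}\itemsep0pt
\item[(a)] If $P$ is a chain that is entered and is not a wire, then $\varphi(P)\ge1+\sum_sa_s(P)$, where $s$ ranges over its distinct terminals.
\item[(b)] If $P$ is a knot with terminals $x,y$, then $\varphi(P)\ge a_x(P)+a_y(P)$. If the parent edge of $x$ and another edge at $x$ enter $P$, then $\varphi(P)\ge2+a_y(P)$.
\item[(c)] If $P$ is a pendant set with root $u$ and is entered, then $\varphi(P)\ge1+a_u(P)$. If all edges of $F$ at $u$ enter it, then $\varphi(P)\ge3$.
\end{enumerate}
\end{lemma}

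\begin{proof}[Proof of Lemma~\ref{lem:credits}]
Sum $\varphi$ over the top chains. Every missing edge contributes at most $5$, and the edges counted by $\chi$ are missing and contribute $4$. Hence
\[
0\le n'+\Lambda-5|H\setminus F|+5|F\setminus H|-\chi+O(\eps n).\qedhere
\]
\end{proof}

We prove Lemma~\ref{lem:invariant} by induction on the nesting of the pieces. We often use that at least two edges of $F$ leave every nonempty set of non-ground nodes.

\subsection{Unions of Members}

Let $P$ be a knot, or a pendant set that is not a loop. An edge that enters $P$ but no member is called \emph{stray}. Comparing the credits term by term, $\varphi(P)$ is at least the sum of the credits of the members, plus the number of branch nodes, plus $3$ for each stray edge. Call members and stray edges \emph{items}, and give a stray edge the value $3$. Every entering edge is associated with one item, which has value at least $1$. This gives the first sentence of the lemma and the first claim of (b).

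Suppose that the parent edge of $x$ and another edge at $x$ enter $P$. If they enter the same member, it is not a wire and has credit at least $2$. An entering parent edge of $y$ adds one more unit, in this member or in another item.

Otherwise two different items give $\varphi(P)\ge2$. Assume $\varphi(P)=2$ and $a_y(P)=1$. Then there is no branch node, and the parent edges of $x$ and $y$ both enter members of credit $1$. These are wires between $x$ and $y$. So each of $x,y$ is a descendant of the other, which is impossible. This proves (b).

For a pendant set the same count applies, and a branch node adds one unit. This proves (c) except for loops.

\subsection{Beads}

Let $Y$ be a chain with terminals $s,t$ and interior $X$. If $Y$ is a single edge, it is bad, since otherwise deleting it would be improving by Lemma~\ref{lem:exchange}. Then $\varphi(Y)\ge3$, as needed. So assume that $Y$ has a joint.

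Deleting the links that are edges splits $X$ into \emph{beads} $B_1,\dots,B_\ell$, numbered from $s$ to $t$. Let $e_i$ be the edge link between $B_i$ and $B_{i+1}$. Let $e_0$ and $e_\ell$ be the first and the last link, if they are edges. If an end link is a knot, the bead containing its interior is an \emph{end bead}. The other beads are \emph{ordinary}. Let $r=r(B)$ be the number of knot links of a bead $B$, and call $B$ \emph{bare} if $r=0$.

For a joint $v$, let $c(v)$ be the sum of the following terms: $2$ for each common edge link at $v$; $2$ for each missing edge at $v$ that enters neither a knot link at $v$ nor a pendant set rooted at $v$; and $1+\varphi(P)$ for each pendant set $P$ rooted at $v$. Let $\iota(B)$ be the number of missing edges inside $B$ that get credit $5$ in none of its knots and pendant sets. Define
\[
\beta(B)=\sum_{\text{joints }v\text{ of }B}(1+c(v))+\sum_{\text{knot links }J\text{ of }B}\varphi(J)+\iota(B)-5+2g(B),
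\]
where $g(B)$ is the number of end links of $Y$ that are knots of $B$.

A \emph{terminal edge} is a missing edge between $X$ and a terminal that does not enter the end link at that terminal. Let $\tau$ be the number of terminal edges. Let $\Omega$ consist of the terminal edges and of all edges of $F$ between different beads. Let $\nu\in\{0,1,2\}$ be the number of end links that are wrong edges. Then
\begin{equation}\label{eq:phi}
\varphi(Y)=\sigma+2\tau+1-3\nu+8\cdot[Y\text{ is bad}],\qquad\text{where }\sigma=|\Omega|+\sum_i\beta(B_i).
\end{equation}
To check this, note that the terms $-5+2g(B_i)$ and $1-3\nu$ together charge $5$ to each edge link between beads, $5$ to each wrong end link, and $2$ to each common end link. The common links recover exactly their charge from $c$ and $\Omega$. Each missing edge gets its due $5$ or $2$.

\paragraph{Bounds on $\beta$.}
By (c), $c(v)\ge2$ if some edge of $F$ at $v$ enters no knot link, and $c(v)\ge4$ if none of them enters a knot link. Let $x$ be a joint between an edge link and a knot $J$ with other terminal $z$. Either $c(x)\ge2$ or all edges of $F$ at $x$ enter $J$. So (b) gives
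\begin{equation}\label{eq:end}
c(x)+\varphi(J)\ge2+a_z(J).
\end{equation}
If that edge link is common and is not the parent edge of $x$, then $c(x)\ge4$, or $c(x)\ge2$ and $a_x(J)=1$. In this case
\begin{equation}\label{eq:end2}
c(x)+\varphi(J)\ge3+a_z(J).
\end{equation}
A joint $z$ between two knots $J,J'$ has $c(z)+a_z(J)+a_z(J')\ge1$, because of its parent edge. We obtain the following bounds.
\begin{enumerate}\itemsep0pt
\item[(B1)] A bare bead with joint $v$ has $\beta\ge c(v)-4\ge0$.
\item[(B2)] An ordinary bead with one knot $J$ and joints $x,z$ has $\beta\ge c(x)+c(z)+\varphi(J)-3\ge c(z)-1+a_z(J)\ge0$.
\item[(B3)] An ordinary bead with $r\ge2$ has $\beta\ge2r-1$.
\item[(B4)] If only the last link $J$ is an end knot of $B$, then $\beta\ge2r-2+a_t(J)+\iota(B)$. If $r=1$ and $x$ is the joint, then $\beta\ge c(x)+\varphi(J)-2$, which is at least $1$ when $c(x)\ge2$.
\item[(B5)] If both end links $J',J$ are knots of $B$, then $\beta\ge a_s(J')+a_t(J)$.
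\end{enumerate}
In particular $\sigma\ge0$. So a bad chain has $\varphi(Y)\ge3$, which gives all claims. From now on $Y$ is not bad.

\paragraph{Sides.}
Each bead has a \emph{left side} $B^-$ and a \emph{right side} $B^+$. For a bare bead, both are $B$. For an ordinary bead with $r=1$ and joints $x,z$ in this order, $B^-=B\setminus\{z\}$ and $B^+=B\setminus\{x\}$. In the other cases, $B^-$ consists of the first joint, its pendant sets and the interior of the first knot, and $B^+$ is symmetric. For an end bead we use only the side facing an edge link.

For an ordinary bead with $r\le1$, let $o^-$ and $o^+$ be the numbers of edges of $F$ that leave $B$ from $B\setminus B^+$ and from $B\setminus B^-$. Both are $0$ for a bare bead. In (B2) we have $c(x)\ge2o^-$ and $c(z)\ge2o^+$, and $\varphi(J)\ge1$ unless $c(x),c(z)\ge4$. Therefore
\begin{equation}\label{eq:out}
\beta\ge3\ \text{ if }\max\{o^-,o^+\}\ge2,\qquad\beta\ge o^-+o^+\ \text{ otherwise.}
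\end{equation}
In particular, if $\beta(B)=0$ then every edge of $F$ leaving $B$ starts in $B^-\cap B^+$.

\subsection{Rearranging the Beads}

Assume that the first link is an edge. A \emph{rearrangement} replaces the edge links by edges of $H_0\cup F$ that string the beads, in any order, into a path from $t$ to a node outside $X$. That node must differ from $t$ unless $Y$ is a loop. Each ordinary bead must be attached once in $B^-$ and once in $B^+$, at distinct nodes if $r=1$. An end bead stays at $t$ and is attached once, in $B^-$.

The beads are bridgeless, counting $t$ as part of an end bead. The pendant sets strictly inside $X$ correspond to those blocks of the beads that the path does not cross, so their number does not increase. By Lemma~\ref{lem:exchange}(a), a rearrangement is an elementary move that preserves $|H|$ and does not increase the cost. Hence \emph{no rearrangement increases the reward or decreases the number of pendant sets}.

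Call a subset of $X$ \emph{sealed} if every missing edge from it to the outside of $X$ ends at $t$, and there is no such edge when $Y$ is a loop. The following rules hold. So do their mirror images, in which $s$ and $t$ are exchanged, also in the meaning of ``sealed''.
\begin{enumerate}\itemsep0pt
\item[(M1)] If $e_0$ is wrong, then $B_1^-$ is sealed. If $Y$ is a loop, then in any case no missing edge joins $B_1^-$ to a node outside $X\cup\{t\}$.
\item[(M2)] Let a missing edge $f$ join $B_1^-$ to $B_j^-$, $j\ge2$. Suppose that $e_0$ is wrong, or that $j\ge3$ and $e_{j-1}$ is wrong. Then $B_{j-1}^+$ is sealed.
\item[(M3)] Let a missing edge $f$ join $B_i^+$ to $B_{i+1}^-$. Then $e_i$ is common, $\omega(f)\le\omega(e_i)$, and the two beads are not both bare.
\item[(M4)] If $e_0$ is the parent edge of $s$, then the parent edge of the first joint ends in $X\cup\{s,t\}$.
\end{enumerate}
For (M1) and (M4), replace $e_0$ by the offending edge. In a loop, an edge to the outside destroys the pendant set $X$. For (M2), replace $e_0$ and $e_{j-1}$ by $f$ and the offending edge, using the order $B_\ell,\dots,B_j,B_1,\dots,B_{j-1}$. If $j=2$ and both edges start at the same node, (M1) applies instead. For (M3), replace $e_i$ by $f$. If both beads are bare, then $f$ ends in a pendant set because $G$ is simple, and this set is destroyed.

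A \emph{unit} is an edge of $\Omega$ or one unit of some $\beta(B_i)$, so there are $\sigma$ units. The units \emph{of a side} of $B$ are those of $\beta(B)$ and the edges of $\Omega$ incident to that side. From (B3) and \eqref{eq:out} we get:
\begin{enumerate}
\item[(S)] Let $B$ be an ordinary bead with $B^-$ sealed. If $B$ is bare, assume that it is not incident to a common end link. Then $B^-$ has at least two units. If $\beta(B)\le2$, at least $2-o^+\ge1$ of them are edges. The same holds for $B^+$ with $o^-$.
\end{enumerate}

Let $a=1$ if the parent edge of $t$ is the last link or enters it, and $a=0$ otherwise. Define $a'$ in the same way for $s$ and the first link. Any other parent edge that enters $Y$ is a terminal edge. We also have:
\begin{enumerate}
\item[(U)] Let $a=1$ and $\ell\ge2$. Then $\beta(B_\ell)\ge1$, or $B_\ell$ is bare and the parent edge of its joint is in $\Omega$. We call this unit the \emph{last unit}.
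\end{enumerate}
Indeed, for $r\ge1$ this follows from (B2)--(B4). If $B_\ell$ is bare and the parent edge of its joint enters a pendant set, then $c\ge2+3$ by (c), and $\beta\ge1$. Otherwise use the mirror image of (M4).

\subsection{Chains with No Wrong End}

Here $\varphi(Y)=\sigma+2\tau+1\ge1$. If $\tau\ge1$, then $\varphi(Y)\ge4$. So let $\tau=0$. We show that $\sigma\ge a+a'$ or $Y$ is a wire.

For $\ell\ge2$ use (U) and its mirror image. The two units are distinct, because distinct nodes have distinct parent edges.

Let $\ell=1$. If there is no edge link, use (B5). Otherwise, if $r\ge2$, or if $B_1$ is ordinary with $r=1$, then $\beta\ge2$. For an end bead with $r=1$, use \eqref{eq:end} if $a'=0$ and \eqref{eq:end2} if $a'=1$. Finally let $B_1$ be bare and $a+a'\ge1$. By (M4), the parent edge of its joint is a link or enters a pendant set. In the first case $Y$ is a wire. In the second, $c\ge7$ and $\beta\ge3$.

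\subsection{Chains with One Wrong End}

Say that $e_0$ is wrong. Then $\varphi(Y)=\sigma+2\tau-2$, so it suffices to prove
\begin{equation}\label{eq:one}
\sigma+\tau\ge3+a .
\end{equation}

\paragraph{One bead.}
Suppose that $B_1$ is bare. Here we check (a) directly. By (M1), all edges of $F$ leaving $X$ end at $t$. So $\tau\ge1$ and $\varphi(Y)\ge1$. No parent edge enters $Y$, since the forest path would have to return to $t$.

Suppose that $B_1$ is ordinary with $r=1$, knot $J$ and last joint $z$. If $a=1$, then $a_z(J)=1$ or $c(z)\ge4$. So (B2) gives $\beta\ge1+a$, which suffices if $\tau\ge1$. If $\tau=0$, then $o^+\ge2$ by (M1), so $c(z)\ge4$. If also $a=1$, the parent edge of $z$ stays in $B_1$ by (M4), so $a_z(J)=1$ or $c(z)\ge6$. Thus $\beta\ge3+a$.

If $B_1$ is ordinary with $r\ge2$, then $\beta\ge3+a$. This is (B3), improved by \eqref{eq:end2} at the last joint when $a=1$.

Suppose that $B_1$ is an end bead. If $r=1$, deleting $e_0$ saves $1$ and creates only one pendant set, at cost $1-\eps$. This is an improving move by Lemma~\ref{lem:exchange}(a), a contradiction. If $r\ge3$, or if $r=2$ and $\tau+\iota(B_1)\ge1$, use (B4). In the remaining case, let $z$ be the joint between the two knots and let $J$ be the last knot. All edges of $F$ leaving $B_1^-$ end at $z$. So $z$ has at least two further edges in $F$, among them its parent edge. By (b), $c(z)+\varphi(J)\ge2+a$. With \eqref{eq:end} this gives $\beta\ge3+a$.

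\paragraph{At least two beads.}
Assume for contradiction that $\sigma+\tau\le2+a$. Then, whenever we find three units, there are no others, $a=1$, and the last unit is among them.

By (U), $\beta(B_1)\le2$. By (S), $B_1^-$ has two units. Hence every other bead has $\beta\le1$ and $r\le1$. Call a missing edge of $\Omega$ at $B_1^-$ a \emph{chord}. A chord exists by (S), since $e_1$ starts in $B_1^-$ only if $B_1$ is bare. We distinguish four cases, each time excluding the previous ones.

\medskip\noindent{\bf(1)} $\tau\ge1$. Then $\sigma=2$ and $a=1$. So $\beta(B_1)=0$, and exactly two edges of $F$ leave $B_1$: a terminal edge to $t$, and the last unit. The forest path from $t$ goes to the joint of $B_\ell$ and then into $B_1$. It can leave $B_1$ only by returning to $t$, a contradiction.

\medskip\noindent{\bf(2)} A chord $f$ ends in $B_j^-$ with $j\ge3$. Take $j$ minimal and let $B=B_{j-1}$. By (M2) and (S), $B^+$ has two units, and $f$ is not among them. So $B_1^-$ and $B^+$ have exactly two units each, and they share an edge $g$. Thus $\beta(B_1)=0$, and $f,g$ are the only edges of $F$ leaving $B_1$.

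The edge $g$ also ends in $B^-$. Otherwise $o^+(B)=1$ and $o^-(B)=0$, and $B^+$ would have three units. If $g$ were missing, then $j=3$ by minimality, and by (M3) $e_1$ would be a third edge of $F$ leaving $B_1$. So $g=e_1$, $j=3$, and $B_1,B_2$ are bare. The third unit is an edge $h$ at $B_2$. All beads have $\beta=0$, the last unit is $f$ or $h$, and $B_\ell$ is bare.

If $\ell=3$, both $f$ and $h$ end in $B_3$, at least one of them at its joint. Together with $e_3$ they give $c\ge5$, so $\beta(B_3)\ge1$, a contradiction. If $\ell\ge4$, then $h$ ends in $B_\ell$ and $e_2$ is wrong. The mirror image of (M2) seals $B_3^-$. So $B_3^-$ has two units by (S), although $f$ is its only unit.

\medskip\noindent{\bf(3)} A chord ends in $B_j\setminus B_j^-$. Then $o^+(B_j)=1$, and $\beta(B_j)$ is a third unit. If it is the last unit, then $j=\ell$, and the common edge $e_\ell$ gives $o^+(B_j)\ge2$, a contradiction. Otherwise the last unit is a chord to the bare bead $B_\ell$, with $\ell\ge3$. This is case (2).

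\medskip\noindent{\bf(4)} All chords end in $B_2^-$. If none starts in $B_1^+$, then $o^-(B_1)=o^+(B_1)=1$. By (M2) with $j=2$, both edges leaving $B_1$ are in $\Omega$. With $\beta(B_1)\ge2$ we get four units, a contradiction.

So some chord $f$ starts in $B_1^+$. By (M3), $e_1$ is common and one of $B_1,B_2$ has $r=1$. That bead has $\beta\ge1$. With $f$ and $e_1$ we have three units. The last unit is among them, so $\ell=2$.

If $B_2$ is bare, then $e_1,e_2,f$ give $c\ge5$, hence a fourth unit. If $B_2$ is ordinary with $r=1$, then $\beta(B_2)\ge2$ by \eqref{eq:out}. So $B_2$ is an end bead with one joint $x$ and one knot $J$, and $\beta(B_2)=1$. Then $c(x)=2$ and $\varphi(J)=1$, so $a_x(J)=0$ by (b). Hence $e_1$ is the parent edge of $x$. The bead $B_1$ is bare with $\beta=0$, so the parent edge of its joint enters no pendant set and must be $f$. Thus $\omega(f)>\omega(e_1)$, contradicting (M3).

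\subsection{Chains with Two Wrong Ends}

Here $\varphi(Y)=\sigma+2\tau-5$, and only terminal edges enter $Y$. It suffices to prove
\begin{equation}\label{eq:two}
\sigma\ge5,\qquad\text{or}\qquad\sigma\ge4\text{ and }\tau\ge2 .
\end{equation}
By (M1), missing edges leave $X$ from $B_1^-$ only to $t$, and from $B_\ell^+$ only to $s$. In a loop they do not leave $X$ from these sides at all.

\paragraph{One bead.}
If $r\le1$, no edge of $F$ leaves $X$ from $B_1^-\cap B_1^+$. So $\tau=o^-+o^+\ge2$, and $\beta\ge2$ by \eqref{eq:out}. If $r\ge3$, use (B3).

If $r=2$, let $z$ be the joint between the knots $J,J'$, and put $m=c(z)+a_z(J)+a_z(J')$. By \eqref{eq:end}, $\beta\ge2+m+\iota(B_1)$. Take two edges of $F$ leaving $B_1^-\cup\{z\}\cup B_1^+$, and let $i$ of them start at $z$. Each of the others is a terminal edge or is counted by $\iota(B_1)$. Also $m\ge1+i$. This is immediate unless both edges enter the same pendant set at $z$. In that case this set gives $2$, and the parent edge of $z$ gives one more. Hence $\sigma\ge5$.

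\paragraph{At least two beads.}
Assume that \eqref{eq:two} fails, so $\sigma\le4$. By (S), $B_1^-$ and $B_\ell^+$ have at least two units each. Hence every bead has $\beta\le2$, and so $r\le1$ and $o^-,o^+\le1$.

\medskip\noindent{\bf(1)} A missing edge $g$ joins $B_1^-$ to $B_\ell^+$. Call a bead \emph{closed} if all edges of $F$ leaving it are in $\Omega$. Its \emph{score} is $\beta$, plus $1$ if it is closed. Any $i\ge1$ closed beads are incident to at least $i+1$ edges of $\Omega$, because two edges leave each of them and two leave their union. As $\Omega\ne\emptyset$, the total score is at most $\sigma-1\le3$.

By \eqref{eq:out}, a bead with a sealed side has score at least $1$. If $g$ ends in $B_\ell^-$, then $B_{\ell-1}^+$ is sealed by (M2). Otherwise we say that $g$ is \emph{blocked} at $B_\ell$. Then $o^+(B_\ell)=1$, and $B_\ell$ is closed or has $o^-=1$, so its score is at least $2$. The mirror statements hold at $B_1$. Therefore $\ell\le3$, $g$ is not blocked at both ends, and for $\ell=3$ it is blocked at neither.

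If $\ell=3$, both sides of $B_2$ are sealed and its score is $1$. So $\beta(B_2)=0$, and $B_2$ has two edges of $\Omega$, none of which leaves $X$. Each of two edges of $F$ leaving $X$ is a terminal edge or is counted by $o^+(B_1)$ or $o^-(B_3)$. Together with $g$ we have five units, a contradiction.

If $\ell=2$, assume by symmetry that $g$ is not blocked at $B_2$. Then $B_1$ is closed. Suppose that $B_2$ is closed too. Then $\tau\ge2$, and a fourth unit is $\beta(B_1)$ if $g$ is blocked at $B_1$, and $e_1$ by (M3) otherwise. So \eqref{eq:two} holds, a contradiction.

Hence $B_2$ is not closed, and so $g$ is blocked at $B_1$. The units are $\beta(B_1)$, $\beta(B_2)$, $g$, and a second edge $h$ leaving $B_1$, which starts in $B_1^+$. Exactly one edge $f$ of $F\setminus\Omega$ leaves $X$, and it starts at the first joint of $B_2$. So $h$ leaves $X$ as well, and ends at $t$. The rearrangement $t,h,B_1,g,B_2,f$ increases the reward, a contradiction.

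\medskip\noindent{\bf(2)} No missing edge joins $B_1^-$ to $B_\ell^+$. Suppose that these sides share a unit. Then $\ell=2$, both beads are bare, and the unit is $e_1$. The second edges leaving $B_1$ and $B_2$ go to $t$ and to $s$, respectively. Replacing $e_0,e_2$ by them increases the reward, a contradiction.

So the two sides have exactly two units each, and there are no other units. The middle beads have $\beta=0$. By (S) and \eqref{eq:out}, either $\beta(B_1)=0$ and $B_1^-$ has two edges of $\Omega$, or $\beta(B_1)=o^+(B_1)=1$ and it has one. In both cases these edges start in $B_1^-\cap B_1^+$, and one of them is missing. The mirror statement holds for $B_\ell$. Since $\tau\le1$, we may assume that a missing edge $f$ joins $B_1^-$ to some bead $B_j$. It ends in $B_j^-$. If $j=\ell$, then $f$ ends outside $B_\ell^+$, so $B_\ell$ has $r=1$ and $f$ ends at its first joint. In that case $e_{\ell-1}$ is wrong, because $o^-(B_\ell)\le1$.

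If $j=2$, then $e_1$ is common by (M3), so $\ell\ge3$. Then $e_1$ is a unit of $B_1^-$ and ends in a bead with $\beta=0$. So $B_1$ and $B_2$ are both bare, contradicting (M3).

If $j\ge3$, then $B_{j-1}$ has two edges of $\Omega$ by (M2) and (S). At most one of them goes to $B_1^-$. So one, say $h$, goes to $B_\ell^+$, and $h$ is missing. If $j=\ell$, then (M3) makes $e_{\ell-1}$ common, a contradiction. If $j<\ell$, the mirror image of (M2) shows that $B_j$ has two edges of $\Omega$ as well. Then all four units are edges between $B_1\cup B_\ell$ and $B_{j-1}\cup B_j$. No edge of $F$ leaves the union of these four beads, a contradiction.

\medskip
This proves (a), and the first sentence of Lemma~\ref{lem:invariant} for chains.

\subsection{Loops}

It remains to prove (c) for a loop $Y$ with root $u$ that is not bad. Since $G$ is simple, $Y$ does not consist of a single bare bead. In particular it is not a wire, and the first claim follows from (a).

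Suppose that all edges of $F$ at $u$ enter $Y$. There are at least two of them, so $\tau\ge\nu$. We show $\varphi(Y)\ge3$ using \eqref{eq:phi}.

If $\nu=2$, then $\tau\ge2$ and $\sigma\ge4$ by \eqref{eq:two}, which suffices.

If $\nu=1$, say that $e_0$ is wrong. By (M1) and (S), $B_1^-$ has two units that are not terminal edges. Hence $\sigma\ge3$ and $\tau\ge1$, which suffices.

If $\nu=0$, we may assume $\tau=0$, and we need $\sigma\ge2$. For $\ell=1$ this follows from (B3) and \eqref{eq:out}. For $\ell\ge2$, each of $B_1$ and $B_\ell$ has $\beta\ge1$ or is bare. If it is bare, then by (M1) every edge of $F$ leaving it, other than its end link, is in $\Omega$. So each of the two beads has a unit. If $\sigma=1$, this unit is an edge between them, and no edge of $F$ leaves $B_1\cup B_\ell\cup\{u\}$. This is impossible.

The proof of Lemma~\ref{lem:invariant} is complete.\qed

\end{document}
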